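# Extension of currents, null loci and the Morse inequality on compact Kähler manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove three statements on an arbitrary compact Kähler manifold. Every closed positive current in the restriction of a Kähler class to an analytic subset extends, which answers the question of Coman–Guedj–Zeriahi and Collins–Tosatti. The non-Kähler locus of every pseudoeffective class equals its null locus, as conjectured by Collins–Tosatti. The volume is $C^1$ on the big cone, which gives the transcendental Morse inequality for differences of nef classes and the cone duality conjectured by Boucksom–Demailly–Păun–Peternell.

## 1. Results

Throughout, $(X,\omega)$ is a connected compact Kähler manifold of dimension $n$, $\theta$ is a smooth closed real $(1,1)$-form, and $\alpha=\{\theta\}$. A function is *strictly $\theta$-psh* if it is $(\theta-\varepsilon\omega)$-psh for some $\varepsilon>0$. A function on an analytic subset is $\theta$-psh if it is locally the restriction of a $\theta$-psh function. By [FN], this agrees with the intrinsic definition.

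The paper [CT14] belongs to a program of proving for transcendental classes what is proved for line bundles by extending or counting sections. We settle three problems of this program.

### Extension

**Theorem A.** *Let $V\subset X$ be any closed analytic subset and $\varphi\not\equiv-\infty$ a $\theta$-psh function on $V$. Suppose that $\varphi\le\Psi|_V$ for some strictly $\theta$-psh function $\Psi$ on $X$. Then $\varphi=\Phi|_V$ for some $\theta$-psh function $\Phi$ on $X$. If $\varphi$ is strictly $\theta$-psh, then $\Phi$ can be chosen strictly $\theta$-psh.*

*In particular, every $\omega$-psh function on $V$ extends to an $\omega$-psh function on $X$.*

The last assertion was known for Hodge classes [CGZ13] and for Kähler classes in the real Néron–Severi space [CGZ22]. For general Kähler classes it was known for Kähler currents on smooth $V$, assuming either analytic singularities [CT14] or a holomorphic retraction of a neighbourhood onto $V$ (Ning–Wang–Zhou).

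### Null loci

The non-Kähler locus $E_{nK}(\alpha)$ is the intersection of the polar sets of the Kähler currents with analytic singularities in $\alpha$. It is $X$ if $\alpha$ is not big. For an irreducible subvariety $V$ of dimension $k>0$, put
$$m(\varepsilon)=\sup_u\int_{V_{\rm reg}}\big\langle(\theta+\varepsilon\omega+dd^cu)|_{V_{\rm reg}}^{\,k}\big\rangle,\qquad \langle\alpha^k\rangle_{X|V}=\lim_{\varepsilon\downarrow0}m(\varepsilon).\tag{1}$$
Here $u\in PSH(X,\theta+\varepsilon\omega)$ with $u|_V\not\equiv-\infty$, brackets denote non-pluripolar products, and $\sup\emptyset=0$. The function $m$ is nondecreasing. By (Q1) and (Q2) below, the limit is unchanged if one uses only $u$ with analytic singularities, as in [C22].

**Theorem B.** *Let $\alpha$ be pseudoeffective. Every irreducible component $V$ of $E_{nK}(\alpha)$ satisfies $\langle\alpha^{\dim V}\rangle_{X|V}=0$. Hence*
$$E_{nK}(\alpha)=\bigcup_{\langle\alpha^{\dim V}\rangle_{X|V}=0}V .$$

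This is the main conjecture of Collins–Tosatti [C22]. It was known for real divisor classes on projective manifolds (Nakamaye; [ELMNP]), for nef classes [CT15], for classes with a Zariski decomposition [C22], and for divisorial components (Vu, following Witt Nyström).

### The volume

Let $\mathcal M\subset H^{n-1,n-1}(X,\mathbb R)$ be the movable cone. It is the closed convex cone generated by the classes $\pi_*(a_1\cdots a_{n-1})$, where $\pi:X'\to X$ is a smooth modification and the $a_i$ are Kähler classes.

**Theorem C.** *The volume is $C^1$ on the big cone, and*
$$\frac{d}{dt}\Big|_{t=0}\operatorname{vol}(\alpha+t\beta)=n\langle\alpha^{n-1}\rangle\cdot\beta\qquad\text{for all }\beta\in H^{1,1}(X,\mathbb R).$$
*Consequently:*

1. *$\langle\alpha^{n-1}\rangle\cdot\alpha=\operatorname{vol}(\alpha)$ for every big class $\alpha$.*
2. *$\operatorname{vol}(a-b)\ge a^n-n\,a^{n-1}\cdot b$ for all nef classes $a,b$.*
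3. *The pseudoeffective cone and $\mathcal M$ are dual.*

These three consequences were conjectured in [BDPP]. Witt Nyström proved the theorem for projective $X$ [WN], after [BDPP] and [BFJ] had treated divisor classes. On general Kähler manifolds, Popovici [Po], improving on Xiao, proved that $a-b$ is big when the right side of (2) is positive. Witt Nyström and Vu proved differentiability in divisorial directions. I do not prove the stronger Morse conjecture involving integrals over index sets.

This account reflects the literature as I know it; I could not check for very recent preprints. The three proofs are logically independent.

## 2. Quoted results

"Analytic singularities" means locally of the form $c\log\sum|f_i|^2+O(1)$, and smooth off the polar set.

**(Q1)** Every strictly $\theta$-psh function lies below one with analytic singularities [De]. Every proper analytic subset $Y$ is the polar set of a quasi-psh function $F_Y\le0$ with analytic singularities, which can be chosen with $F_Y\le\log d(\cdot,Y)$ [DP, Lemma 2.1]. If $\alpha$ is big, some strictly $\theta$-psh function with analytic singularities has polar set exactly $E_{nK}(\alpha)$ [B04].

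**(Q2)** Non-pluripolar products are multilinear, put no mass on proper analytic subsets, and agree with Bedford–Taylor products on open sets where the potentials are locally bounded. If $u\le v+O(1)$ are $\theta$-psh, then
$$\int_X\langle(\theta+dd^cu)^p\rangle\wedge\omega^{n-p}\le\int_X\langle(\theta+dd^cv)^p\rangle\wedge\omega^{n-p}.$$
For big $\alpha$, the class $\langle\alpha^p\rangle$ is that of $\langle T_{\min}^p\rangle$, where $T_{\min}$ has minimal singularities, and $\operatorname{vol}(\alpha)=\langle\alpha^n\rangle$. See [BEGZ, DDL18].

**(Q3)** Extended by zero outside the big cone, $\operatorname{vol}$ is continuous. On the big cone, $\operatorname{vol}^{1/n}$ is positive, concave and homogeneous of degree one. For big $\alpha$ there are smooth modifications with $\pi^*\alpha=a+\{E\}$, where $a$ is Kähler and $E$ is an effective real divisor, such that $a^n$ is arbitrarily close to $\operatorname{vol}(\alpha)$. Also $\langle\alpha^{n-1}\rangle\in\mathcal M$. See [B02, BDPP, BEGZ].

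**(Q4)** [DDL21, Lemma 4.3] Let $\gamma$ represent a big class on a connected compact Kähler $k$-fold. Let $u\le v$ be $\gamma$-psh, with non-pluripolar Monge–Ampère masses $0<m_u\le m_v$. If $b>1$ and $b^k(1-m_u/m_v)<1$, then there is a $\gamma$-psh function $h\not\equiv-\infty$ with $h+(b-1)v\le bu$.

We write $\widetilde\max$ for a regularized maximum with sufficiently small parameter. We also use the following elementary gluing principle.

**(G)** Let $\psi_j$ be $\gamma$-psh on the members $\Omega_j$ of a finite open cover, and put $\psi(x)=\max_{j:\,x\in\Omega_j}\psi_j(x)$. If $\limsup_{x'\to x}\psi_j(x')\le\psi(x)$ for all $j$ and all $x\in\partial\Omega_j$, then $\psi$ is $\gamma$-psh.

Indeed, $\psi$ is upper semicontinuous and is touched from below at each point by a $\gamma$-psh function.

## 3. Proof of Theorem A

We construct a decreasing sequence of global approximate extensions by Perron's method.

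By (Q1), after subtracting a constant, we may assume that $\Psi\le0$ has analytic singularities, with polar set $Z$. Replace $\Psi$ by $(1-\delta)\Psi$, which is still strictly $\theta$-psh for small $\delta>0$. Then
$$g=\varphi-\Psi\ \text{ on }V\setminus Z,\qquad g=-\infty\ \text{ on }V\cap Z$$
is upper semicontinuous and nonpositive on $V$. (For $\theta=\omega$, simply take $\Psi=0$.) Let
$$\mathcal H=\{f\in C^\infty(X):\Psi+f\text{ is strictly }\theta\text{-psh}\}.$$

**Lemma 3.1.** *Let $f\in\mathcal H$ and $h\in C^0(V)$ satisfy $g<h<f$ on $V$. Then some $p\in\mathcal H$ satisfies $p<f$ on $X$ and $g<p<h$ on $V$.*

*Proof.* Let $\mathcal F=\{p\in\mathcal H: p<f\text{ on }X,\ p<h\text{ on }V\}$. This family contains $f-C$ for large $C$, and regularized maxima show that it is directed upwards. Put $U=\sup_{p\in\mathcal F}p$, a bounded lower semicontinuous function. By compactness and directedness, it suffices to prove $U>g$ on $V$.

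First,
$$U=f\quad\text{on }X\setminus V.\tag{2}$$
Indeed, $f+\widetilde\max(cF_V-c,-C)$ belongs to $\mathcal F$ for $C$ large and $c>0$ small, and we let $c\to0$.

Choose $t>0$ so small that $g'=(1-t)g+t<h$ on $V$. Since $g'\ge g+t$, it suffices to prove $g'\le U$ on $V$. Suppose instead that $g'-U$ attains a maximum $D>0$ on $V$, at a point $x_0$. Then $x_0\notin Z$.

Near $x_0$, extend $\varphi$ to a $\theta$-psh function $\tilde\varphi$ and put $G=(1-t)(\tilde\varphi-\Psi)+t$. Then $G|_V=g'$ and $\Psi+G$ is strictly $\theta$-psh. Take a small coordinate ball $B=\{|z|<r\}$ centred at $x_0$, with $\bar B\cap Z=\emptyset$ and $G<f$ on $\bar B$. Put
$$G'=G-D+\varepsilon(r^2/2-|z|^2).$$
For small $\varepsilon>0$, the function $\Psi+G'$ is strictly $\theta$-psh, $G'(x_0)>U(x_0)$, and
$$G'<f\ \text{ on }\bar B,\qquad G'<h\ \text{ on }\bar B\cap V,\qquad G'<U\ \text{ on }\partial B.\tag{3}$$
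The last inequality holds on $V$ by the definition of $D$, and off $V$ by (2).

Convolution gives smooth functions $G_j\downarrow G'$ near $\bar B$ with $\Psi+G_j$ strictly $\theta$-psh. By compactness and lower semicontinuity of $U$, some $G_j$ satisfies (3). Some $p\in\mathcal F$ then exceeds $G_j$ on $\partial B$. The function equal to $\widetilde\max(p,G_j)$ on $B$ and to $p$ elsewhere lies in $\mathcal F$ and exceeds $U$ at $x_0$. This is a contradiction. ∎

Choose continuous functions $h_j>g$ decreasing to $g$ on $V$, and set $f_0=1$. Given $f_j\in\mathcal H$ with $f_j>g$ on $V$, apply the lemma with $h=\min(f_j,h_j)-\varepsilon$ for small $\varepsilon$. We obtain $f_{j+1}\in\mathcal H$ with $f_{j+1}<f_j$ on $X$ and $g<f_{j+1}<h_j$ on $V$.

The decreasing limit $\Phi=\lim(\Psi+f_j)$ is $\theta$-psh and equals $\varphi$ at every point of $V$. For the strict statement, apply this to $\theta-\varepsilon\omega$. ∎

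## 4. Proof of Theorem B

As in [CT14, CT15], we glue a Kähler current on a pinched neighbourhood of $V$ to a global one. The new point is the construction of the global barrier without nefness. Let $d$ be the distance defined by $\omega$.

### 4.1. Attenuation

For a quasi-psh function $u\le0$ and $c>0$, put
$$M(x,\sigma)=\max_{d(x,x')\le e^{-\sigma}}u(x'),\qquad \hat u_c(x)=\inf_{\sigma\ge0}\big(M(x,\sigma)+c\sigma\big).$$
Thus $u\le\hat u_c\le0$. Part (a) below is a form of the Kiselman–Demailly attenuation of singularities.

**Lemma 4.1.** *There is $A\ge1$, depending only on $(X,\omega)$, such that the following holds for every smooth closed $\gamma$ and every $\gamma$-psh $u\le0$.*

*(a) For each $c>0$ there is $u_c\in PSH(X,\gamma+Ac\,\omega)$ with $u_c\ge\hat u_c$.*

*(b) There is a constant $C$ such that $\hat u_c(x)\ge u(y)-C$ whenever $c_0,c\in(0,1]$, $s\ge C$, and*
$$d(x,y)\le e^{-s/2},\qquad u(y)\ge-c_0s/8,\qquad cs\ge8\big(\hat u_{c_0}(y)-u(y)+1\big).$$

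*Proof.* Fix finitely many charts $z_j$, defined near $\{|z_j|\le4\}$, such that the sets $\{|z_j|<1\}$ cover $X$. Put $U_j=\{|z_j|<2\}$. Write $\gamma=dd^c\rho_j$, and for $|z_j(x)|<3$ and $\sigma\geq0$ set
$$g_j(x,\sigma)=\max_{|z_j(x')-z_j(x)|\le e^{-\sigma}}(u+\rho_j)(x')-\rho_j(x).$$
This is convex and nonincreasing in $\sigma$. Comparing balls gives a constant $\lambda$, depending only on the charts and $\omega$, and a constant $C_0$, such that on $\bar U_j$
$$g_j(x,\sigma+\lambda)\le M(x,\sigma)+C_0e^{-\sigma},\qquad M(x,\sigma+\lambda)\le g_j(x,\sigma)+C_0e^{-\sigma}.\tag{4}$$

(a) Choose $\sigma_0>0$ with $C_0e^{-\sigma_0}\le c$. The function $g_j(x,\operatorname{Re}\zeta)+\rho_j(x)$ is psh in $(x,\zeta)$. By Kiselman's minimum principle [Ki],
$$v_j(x)=\inf_{\sigma>\sigma_0}\big(g_j(x,\sigma)+c\sigma\big)$$
is $\gamma$-psh. By (4), $v_j\ge\hat u_c-(\lambda+1)c$ on $\bar U_j$, and $v_j\le v_i+2(\lambda+1)c$ on $\bar U_i\cap\bar U_j$.

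Hence the functions $v_j-(\lambda+1)c|z_j|^2$ on $U_j$ satisfy the boundary condition in (G). Choose $A$ with $(\lambda+1)dd^c|z_j|^2\le A\omega$ for all $j$. Their maximum, plus a constant, is the required $u_c$.

(b) Put $\Delta=\hat u_{c_0}(y)-u(y)$. For $\sigma\ge s/8$,
$$M(y,\sigma)+c_0\sigma\ge u(y)+c_0s/8\ge0\ge M(y,s/8).$$
For $\sigma\le s/8$, monotonicity gives the same lower bound $M(y,s/8)$. Therefore $M(y,s/8)\le u(y)+\Delta$.

Choose $j$ with $x\in U_j$. For large $s$, the coordinate ball of radius $e^{-s/4}$ about $x$ lies in the $d$-ball of radius $e^{-s/8}$ about $y$. The coordinate ball of radius $e^{-3s/8}$ about $x$ contains $y$. So
$$g_j(x,s/4)\le u(y)+\Delta+\tfrac12,\qquad g_j(x,3s/8)\ge u(y)-\tfrac12 .$$
By convexity, the slope of $g_j(x,\cdot)$ beyond $3s/8$ is at least $-8(\Delta+1)/s\ge-c$. Together with monotonicity, this gives $g_j(x,\sigma)+c\sigma\ge u(y)-\frac12$ for all $\sigma\ge0$. The first inequality in (4) finishes the proof. ∎

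### 4.2. Gluing with controlled pinching

Let $V\subset X$ be a connected compact submanifold with $0<\dim V<n$, and put $s(x)=-\log d(x,V)$. The comparison of charts below is modelled on Błocki–Kołodziej [BK].

**Lemma 4.2.** *There is $A'>0$, depending only on $(X,V,\omega)$, with the following property. Let $\varphi\not\equiv-\infty$ be $(\theta-\eta\omega)$-psh on $V$, let $0<\kappa\le\eta/A'$, and let $w$ be strictly $\theta$-psh on $X$. Suppose that for all $y\in V$ and all $x\notin V$ with $s=s(x)$ sufficiently large,*
$$d(x,y)\le e^{-s/2}\ \text{ and }\ \varphi(y)\ge-\kappa s\quad\Longrightarrow\quad w(x)\ge-\kappa s.\tag{5}$$
*Then some strictly $\theta$-psh function on $X$ is not identically $-\infty$ on $V$.*

*Proof.* Hypothesis (5) is preserved if we subtract a positive constant from $\varphi$.

Take finitely many charts $(z_j,\xi_j)$, defined near $\{|z_j|\le4,|\xi_j|\le4\}$, in which $V=\{\xi_j=0\}$. Arrange that the sets $U_j'=\{|z_j|<1,|\xi_j|<1\}$ cover $V$, and put $U_j=\{|z_j|<2,|\xi_j|<1\}$. Write $\theta-\eta\omega=dd^c\rho_j$. For $x=(z,\xi)$ with $|z|<3$ and $0<|\xi|<1$, and for $\sigma\ge0$, put
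$$g_j(x,\sigma)=\max_{|\zeta-z|\le e^{-\sigma}}(\varphi+\rho_j)(\zeta,0)-\rho_j(x),\qquad \varphi_j(x)=g_j(x,-\log|\xi|).$$
We may assume $g_j\le0$.

The maximum of a psh function over a ball is continuous in the centre and the positive radius, so $\varphi_j$ is continuous. Moreover $\varphi_j+\rho_j$ is the supremum of $(\varphi+\rho_j)(z+L\xi,0)$ over linear maps $L$ of norm at most one. Thus $\varphi_j$ is $(\theta-\eta\omega)$-psh.

Let $x\in(\bar U_i\cap\bar U_j)\setminus V$ be close to $V$, and put $\sigma=-\log|\xi_i(x)|=s+O(1)$. Comparing balls gives
$$g_i(x,\sigma-\lambda)\ge\varphi_j(x)-O(e^{-s}),$$
where $\lambda\ge1$ depends only on the charts. Convexity and $g_i(x,0)\le0$ then give
$$\varphi_i(x)\ge\frac{\sigma}{\sigma-\lambda}\big(\varphi_j(x)-O(e^{-s})\big).$$
Hence, for $s\ge s_0$ with $s_0$ large,
$$\varphi_j(x)\ge-\kappa s\quad\Longrightarrow\quad\varphi_i(x)\ge\varphi_j(x)-2\lambda\kappa.\tag{6}$$

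Set $\psi_j=\varphi_j-\lambda\kappa|z_j|^2-1$. Choose $A'$ with $2\lambda\,dd^c|z_j|^2\le A'\omega$ for all $j$. Then $\psi_j$ is $(\theta-\frac\eta2\omega)$-psh. Enlarge $s_0$ so that on $\{s\ge s_0\}$:

- (5) holds, the $U_i'$ form a cover, and $|\xi_j|<1/2$ on $\bar U_j$;
- for $x\in\bar U_j\setminus V$, a point $y\in V$ realizing the maximum in $\varphi_j(x)$ satisfies $d(x,y)\le e^{-s/2}$ and $\varphi(y)\ge\psi_j(x)$.

None of these requirements on $s_0$ is affected by lowering $\varphi$ by a constant. So we may also assume $\psi_j<-\kappa s_0$. Define
$$\Omega_j=\{x\in U_j\setminus V:\ s(x)>s_0,\ \psi_j(x)>-\kappa s(x)\}.$$

Let $x\in\partial\Omega_j\setminus V$. Then $\psi_j(x)\ge-\kappa s(x)$, so $s(x)>s_0$. If $\psi_j(x)=-\kappa s(x)$, then $w(x)\ge\psi_j(x)$ by (5). Otherwise $|z_j(x)|=2$. In that case choose $i$ with $x\in U_i'$; by (6), $\psi_i(x)>\psi_j(x)$, and so $x\in\Omega_i$.

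Thus (G) applies on $X\setminus V$ to $w$ and the pairs $(\Omega_j,\psi_j)$. The resulting function is bounded above, so it extends to a strictly $\theta$-psh function $\Psi$ on $X$.

Finally, let $y=(z,0)\in U_i'$ satisfy $\varphi(y)>-\infty$. As $\xi\to0$, the values $\psi_i(z,\xi)$ stay bounded below, so eventually $(z,\xi)\in\Omega_i$. Upper semicontinuity gives $\Psi(y)>-\infty$. ∎

### 4.3. The barrier

**Proposition 4.3.** *Let $V$ be as in §4.2, of dimension $k$, and let $Z$ be an analytic set not containing $V$. Suppose that some strictly $\theta$-psh function $K$ satisfies*
$$K\ge N\log d(\cdot,V\cup Z)-O(1)\tag{7}$$
*for some $N\ge1$. If $m:=\langle\alpha^k\rangle_{X|V}>0$, then some strictly $\theta$-psh function on $X$ is not identically $-\infty$ on $V$.*

*Proof.* Rescale $\omega$ so that $\theta+dd^cK\ge\omega$. Adding a point to $Z$, assume $Z\ne\emptyset$. Write $\theta_\varepsilon=\theta+\varepsilon\omega$.

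**Step 1: constants.** We have $\operatorname{vol}(\{\theta_\varepsilon\}|_V)\ge m$ for every $\varepsilon>0$, so $\alpha|_V$ is big by (Q3). Fix a $(\theta-\eta_0\omega)$-psh function $\psi$ on $V$, with $\eta_0>0$. Put $m_1=\operatorname{vol}(\{\theta_1\}|_V)$. Choose positive constants in the following order.

1. $b_0>1$ with $b_0^k\big(1-\frac{m}{2m_1}\big)<1$, and $\eta=(1-1/b_0)\eta_0/6$.
2. $\beta$ with $\beta(dd^cF_Z-\theta)\ge-\eta\omega$.
3. $B=16AN$, and $\delta<1/2$ with $2\delta(2B+1)^k<1$.
4. $\varepsilon\le\min(\eta,1/3)$ with $m(\varepsilon)\le(1+\delta)m$, and $c_0=\varepsilon/(2A)$.
5. $\kappa=\min(\eta/A',\,c_0/8,\,\beta/4)$.
6. $\tau\le c_0$ with $2AN\tau<\kappa\beta/(1+\beta)$.

By (1), there is a $\theta_\tau$-psh function $u\le0$ on $X$ whose mass on $V$ is at least $(1-\delta)m$. Apply Lemma 4.1 to $u$ with $\gamma=\theta_\tau$. Put $\Delta=\hat u_{c_0}-u$ where $u$ is finite, so that $0\le\Delta\le-u$.

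**Step 2: a Kähler current on $V$.** The functions $u\le u_{c_0}$ are both $\theta_\varepsilon$-psh on $X$. Their masses on $V$ with respect to $\theta_\varepsilon$ therefore lie in $[(1-\delta)m,(1+\delta)m]$. By (Q4) with $b=2B+1$, there is $\varphi_1\in PSH(V,\theta_\varepsilon)$ with $\varphi_1\le u-2B\Delta$ wherever $u$ is finite.

Next we use (Q4) as in an argument of Darvas–Xia. Applied to $u|_V\le\max(u|_V,\psi)$ with $b=b_0$, it gives $h\in PSH(V,\theta_\varepsilon)$ such that
$$\varphi_2:=b_0^{-1}\big(h+(b_0-1)\psi\big)\le u,\qquad\theta_\varepsilon+dd^c\varphi_2\ge6\eta\omega .$$
Put $\varphi_0=(\varphi_1+\varphi_2)/2$. Then $\theta+dd^c\varphi_0\ge2\eta\omega$ on $V$. Wherever $\varphi_0$ is finite, $u$ is finite and
$$\varphi_0\le u-B\Delta\le0.\tag{8}$$
By the choice of $\beta$, the function
$$\varphi=(1+\beta)\varphi_0+\beta F_Z|_V$$
is $(\theta-\eta\omega)$-psh on $V$. It is not identically $-\infty$, since $V\not\subset Z$.

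**Step 3: a Kähler current on $X$.** For each positive multiple $c\le3c_0$ of $\tau$, put $t_c=2Ac\le1$ and
$$w_c=(1-t_c)u_c+t_cK.$$
Since $\theta+dd^cu_c\ge-(\tau+Ac)\omega\ge-t_c\omega$, we have $\theta+dd^cw_c\ge t_c^2\omega$. The finite maximum $w=\max_cw_c$ is strictly $\theta$-psh.

**Step 4: verification of (5).** Let $s=s(x)$ be large, and let $y\in V$ satisfy $d(x,y)\le e^{-s/2}$ and $\varphi(y)\ge-\kappa s$. Both summands of $\varphi$ are nonpositive. Therefore
$$u(y)\ge\varphi_0(y)\ge-\frac{\kappa s}{1+\beta}\ge-\frac{c_0s}8,\qquad \log d(y,Z)\ge-\frac{\kappa s}{\beta}\ge-\frac s4 .$$
So $d(x,Z)\ge e^{-s/4}-e^{-s/2}\ge e^{-s}$, and (7) gives $K(x)\ge-Ns-O(1)$. Here and below, $O(1)$ is uniform in $x$ and $y$.

Let $c$ be the least multiple of $\tau$ with $cs\ge8(\Delta(y)+1)$. Then
$$cs\le8\Delta(y)+8+\tau s\le3c_0s$$
for large $s$. Lemma 4.1 gives $u_c(x)\ge u(y)-O(1)$. Using (8),
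$$\begin{aligned}w(x)&\ge u(y)-2ANcs-O(1)\\&\ge u(y)-B\Delta(y)-2AN\tau s-O(1)\\&\ge-\Big(\frac{\kappa}{1+\beta}+2AN\tau\Big)s-O(1).\end{aligned}$$
By the choice of $\tau$, this is at least $-\kappa s$ for large $s$. Lemma 4.2 now applies. ∎

### 4.4. Conclusion

If $\alpha$ is not big, then $E_{nK}(\alpha)=X$ and the theorem follows from (Q3). Let $\alpha$ be big, and let $K$ be a strictly $\theta$-psh function with analytic singularities and polar set $E_{nK}(\alpha)$.

Restricting $K$ shows that every subvariety not contained in $E_{nK}(\alpha)$ has positive restricted volume. Also, $E_{nK}(\alpha)$ has no isolated points. Near such a point we could replace $K$ by $\max(K,\rho-C)$, with $\rho$ smooth and strictly $\theta$-psh, and then apply (Q1).

Suppose that a component $V$ of $E_{nK}(\alpha)$ has positive restricted volume. Take an embedded resolution $\pi:X'\to X$ of $V$ that is an isomorphism over its generic point, and let $V'$ be the smooth strict transform. Pulling back the competitors in (1) shows that $\pi^*\alpha$ has positive restricted volume on $V'$.

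Adding to $\pi^*K$ a small quasi-psh function with logarithmic poles on the exceptional divisors gives a strictly $\pi^*\theta$-psh function. Its polar set is $V'\cup Z$ with $V'\not\subset Z$, because $V$ is a component. It satisfies (7) by the Łojasiewicz inequality.

Proposition 4.3 gives a strictly $\pi^*\theta$-psh function that is finite almost everywhere on $V'$. It descends to a strictly $\theta$-psh function on $X$ that is finite at some point of $V$. By (Q1), this point is not in $E_{nK}(\alpha)$, a contradiction. ∎

## 5. Proof of Theorem C

The case $n=1$ is trivial, so let $n\ge2$. Let $\alpha$ be big, normalized by $\operatorname{vol}(\alpha)=1$. Let $\ell$ be any supergradient of the concave function $\operatorname{vol}^{1/n}$ at $\alpha$. By homogeneity,
$$\ell(\alpha)=1,\qquad\operatorname{vol}(\beta)^{1/n}\le\ell(\beta)\quad\text{for all big }\beta.\tag{9}$$
We will prove
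$$\ell(\{\omega\})=\langle\alpha^{n-1}\rangle\cdot\{\omega\}.\tag{10}$$
The form $\omega$ is arbitrary and Kähler classes span $H^{1,1}(X,\mathbb R)$, so (10) determines $\ell$. A concave function with a unique supergradient at each point is $C^1$. Thus (10) proves the derivative formula.

We use Hahn–Banach duality as in the work of Sullivan, Harvey–Lawson and Lamari, and the Monge–Ampère and Cauchy–Schwarz argument of Chiose [Ch] and Popovici [Po]. The new point is to apply the latter only to the *defect* in (10), using a vanishingly small part of the Monge–Ampère mass.

### Step 1: a generically smooth current of full mass

Fix a strictly $\theta$-psh function $K\le0$ with analytic singularities, and let $\Omega=\{K>-\infty\}$.

**Lemma 5.1.** *There is a closed positive current $T=\theta+dd^cv$ that is a Kähler form on $\Omega$ and satisfies*
$$\int_\Omega T^n=1,\qquad\int_\Omega T^{n-1}\wedge\omega=\langle\alpha^{n-1}\rangle\cdot\{\omega\}.$$

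*Proof.* Let $u_{\min}\ge K$ be $\theta$-psh with minimal singularities. By (Q1), choose strictly $\theta$-psh functions with analytic singularities
$$u_j\ge(1-1/j)u_{\min}+K/j\ge K.$$
They are smooth on $\Omega$.

Put $v_1=K$ and $v_{j+1}=\widetilde\max(v_j,u_j-C_j)$ on $\Omega$, with regularization error at most $2^{-j}$. Choose $C_j\geq\sup u_j$ so large that $v_{j+1}=v_j$ on the $j$-th member of a compact exhaustion of $\Omega$.

The sequence is locally stationary and bounded above. Its limit $v$ is smooth with $\theta+dd^cv>0$ on $\Omega$, and extends to a $\theta$-psh function on $X$. Since $v\ge u_j-C_j$, (Q2) gives
$$(1-1/j)^p\langle\alpha^p\rangle\cdot\{\omega\}^{n-p}\le\int_\Omega T^p\wedge\omega^{n-p}\le\langle\alpha^p\rangle\cdot\{\omega\}^{n-p}.$$
Let $j\to\infty$. ∎

**Lemma 5.2.** *Every closed positive $(1,1)$-current $R$ on $X$ satisfies*
$$\int_\Omega R\wedge T^{n-1}\le\ell(\{R\}).$$

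*Proof.* First suppose that $R$ has locally bounded potentials on $\Omega$. For $t>0$, (9) and (Q2) give
$$\big(1+t\ell(\{R\})\big)^n\ge\operatorname{vol}(\alpha+t\{R\})\ge\int_\Omega(T+tR)^n\ge1+nt\int_\Omega R\wedge T^{n-1}.$$
The claim follows as $t\to0$.

In general, write $R=\theta'+dd^cr$ with $\theta'$ smooth. Choose $C>0$ with $\theta'+C(\theta+dd^cK)\ge0$. The currents
$$Q_j=\theta'+C\theta+dd^c\max(r+Cv,\,CK-j)$$
are positive, have locally bounded potentials on $\Omega$, and converge weakly to $R+CT$. Apply the first case to $Q_j$, and test against $\chi T^{n-1}$ with $\chi\in C_c^\infty(\Omega)$, $0\le\chi\le1$. Letting $j\to\infty$ and then $\chi\uparrow1$, we get
$$\int_\Omega(R+CT)\wedge T^{n-1}\le\ell(\{R\})+C.$$
Now subtract $C\int_\Omega T^n=C$. ∎

### Step 2: representing the defect

Put $\mu_j=4^{-j}$ for $j\ge1$. Choose a compact exhaustion $L_j$ of $\Omega$ with $\int_{L_j}T^n\ge1-\mu_j$. Choose $\chi_j\in C_c^\infty(\Omega)$ with $0\le\chi_j\le1$ and $\chi_j=1$ on $L_j$.

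**Lemma 5.3.** *There are smooth positive definite $(n-1,n-1)$-forms $\Gamma_j$ on $X$ such that every closed real $(1,1)$-current $R$ satisfies*
$$\int_XR\wedge\Gamma_j=\ell(\{R\})-\int_X\chi_jR\wedge T^{n-1}+\mu_j\frac{\{R\}\cdot\{\omega\}^{n-1}}{\alpha\cdot\{\omega\}^{n-1}}.\tag{11}$$

*Proof.* The right side is a weakly continuous linear functional $\mathcal L$ on closed currents. By Lemma 5.2, it is strictly positive on nonzero closed positive currents. So $\ker\mathcal L$ is a closed subspace of the real $(1,1)$-currents, disjoint from the compact convex set of all positive currents of mass one.

By Hahn–Banach, some smooth form vanishes on $\ker\mathcal L$ and is strictly positive on that compact set. Testing against currents supported at a point shows that the form is positive definite. On closed currents it acts as a multiple of $\mathcal L$, and evaluation on $\omega$ shows that the multiple is positive. Rescale it. ∎

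Taking $R=\omega$ in (11) gives
$$\Lambda_j:=\int_X\omega\wedge\Gamma_j\ \longrightarrow\ \Lambda:=\ell(\{\omega\})-\langle\alpha^{n-1}\rangle\cdot\{\omega\}.$$
In particular $\Lambda\ge0$. We must show that $\Lambda=0$.

For every closed positive current $S\in\alpha$, (11) reads
$$\int_XS\wedge\Gamma_j+\int_X\chi_jS\wedge T^{n-1}=1+\mu_j.\tag{12}$$
With $S=T$ this gives $\int_XT\wedge\Gamma_j\le2\mu_j$. On a fixed compact set $L\subset\Omega$ we have $\omega\le C_LT$. Hence
$$\int_{X\setminus L}\omega\wedge\Gamma_j\longrightarrow\Lambda\qquad\text{for every compact }L\subset\Omega.\tag{13}$$

### Step 3: moving a small mass onto the defect

The smooth volume form
$$\nu_j=(1-2\mu_j)\chi_jT^n+\frac{\mu_j}{\Lambda_j}\,\omega\wedge\Gamma_j$$
has mass at most $1-\mu_j<\operatorname{vol}(\alpha)$. By (Q3), choose $\pi^*\alpha=a+\{E\}$ with $a^n>\int\nu_j$. Yau's theorem gives a Kähler form $S'\in a$ with $S'^n\ge\pi^*\nu_j$.

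The closed positive current $\pi_*(S'+[E])\in\alpha$ is a Kähler form on a dense Zariski open set. Denote this form by $S_j$; all integrals involving it are taken over that set. Then $S_j^n\ge\nu_j$. By (Q2) and Lemma 5.1,
$$\int_XS_j^{n-1}\wedge\omega\le\int_\Omega T^{n-1}\wedge\omega.\tag{14}$$

On $L_j$ we have $S_j^n\ge(1-2\mu_j)T^n$. The arithmetic–geometric mean inequality gives $S_j\wedge T^{n-1}\ge(1-2\mu_j)T^n$ there. By (12),
$$\int_XS_j\wedge\Gamma_j+\int_{L_j}\Big(S_j\wedge T^{n-1}-(1-2\mu_j)T^n\Big)\le1+\mu_j-(1-2\mu_j)(1-\mu_j)\le4\mu_j,\tag{15}$$
and both integrands are nonnegative.

Since $\sum\mu_j<\infty$, the second integrand tends to zero almost everywhere on $\Omega$. So, at almost every point, the eigenvalues of $S_j$ with respect to $T$ have arithmetic mean tending to $1$ and product at least $1-2\mu_j$. They therefore all tend to $1$, that is, $S_j\to T$ almost everywhere.

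Fatou's lemma on a compact set $L\subset\Omega$, together with (14), gives
$$\limsup_j\int_{X\setminus L}S_j^{n-1}\wedge\omega\le\int_{\Omega\setminus L}T^{n-1}\wedge\omega.\tag{16}$$

### Step 4: the defect vanishes

Wedge the inequality $\omega\le(\operatorname{tr}_{S_j}\omega)S_j$ with $\Gamma_j$. Regarding top-degree forms as densities, we obtain
$$\frac{\mu_j}{\Lambda_j}(\omega\wedge\Gamma_j)^2\le(S_j^n)(\omega\wedge\Gamma_j)\le n\,(S_j^{n-1}\wedge\omega)(S_j\wedge\Gamma_j).$$
Take square roots and integrate over $X\setminus L$. By Cauchy–Schwarz and (15),
$$\frac{\mu_j}{\Lambda_j}\Big(\int_{X\setminus L}\omega\wedge\Gamma_j\Big)^2\le4n\mu_j\int_{X\setminus L}S_j^{n-1}\wedge\omega .$$
Cancel $\mu_j$ and let $j\to\infty$. By (13) and (16),
$$\Lambda^2\le4n\Lambda\int_{\Omega\setminus L}T^{n-1}\wedge\omega .$$
The integral tends to zero as $L$ exhausts $\Omega$. Hence $\Lambda=0$, which proves (10) and the derivative formula.

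### Step 5: the consequences

These deductions are known ([BDPP] and Boucksom's appendix to [WN]); we include them for completeness.

*Statement 1* is Euler's identity for the homogeneous function $\operatorname{vol}$.

*Statement 2.* By continuity, assume that $a$ and $b$ are Kähler. Let $t_0=\sup\{t\in[0,1]:a-tb\text{ is big}\}$. For $0\le t<t_0$, adding a Kähler form in $tb$ to a positive current in $a-tb$ and using (Q2) gives
$$\frac d{dt}\operatorname{vol}(a-tb)=-n\langle(a-tb)^{n-1}\rangle\cdot b\ge-n\,a^{n-1}\cdot b.$$
Thus $\operatorname{vol}(a-t_0b)\ge a^n-n\,a^{n-1}\cdot b$. If $t_0=1$, this is the claim. If $t_0<1$, the left side is zero, and the claim follows as well.

*Statement 3.* Pseudoeffective classes are nonnegative on $\mathcal M$. Conversely, suppose that $\beta$ is nonnegative on $\mathcal M$ but not pseudoeffective. Then $\alpha_t=\beta+t\{\omega\}$ is big exactly for $t>t_0$, where $t_0>0$. For such $t$ we have $\langle\alpha_t^{n-1}\rangle\in\mathcal M$, so
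$$\operatorname{vol}(\alpha_t)=\langle\alpha_t^{n-1}\rangle\cdot\alpha_t\ge t\,\langle\alpha_t^{n-1}\rangle\cdot\{\omega\}=\frac tn\frac d{dt}\operatorname{vol}(\alpha_t).$$
Hence $t^{-n}\operatorname{vol}(\alpha_t)$ is positive and nonincreasing on $(t_0,\infty)$. But it tends to zero as $t\downarrow t_0$, a contradiction. ∎
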